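\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\mn}{\sqrt{-1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\ve}{\epsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Transcendental Morse inequalities]{Transcendental Morse inequalities and the space of almost calibrated $(1,1)$ forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Outside the hypercritical phase, almost calibrated $(1,1)$ forms can be indefinite, and pluripotential theory no longer applies to them. For integral classes the natural substitute is Demailly's holomorphic Morse inequality. For real classes this inequality is a conjecture of Demailly and Boucksom-Demailly-P\u{a}un-Peternell. We prove the conjecture on every projective manifold. More generally we prove it on every compact K\"ahler manifold with an algebraic approximation, and hence on all compact K\"ahler manifolds of dimension at most three. We also prove a version for the Monge-Amp\`ere energy. As an application, on any compact K\"ahler surface and in every phase, a solution of the deformed Hermitian-Yang-Mills equation minimizes the Kempf-Ness functional of Collins-Yau.
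\end{abstract}

\maketitle

\section{Introduction}

Fix a compact connected K\"ahler manifold $(X,\omega)$ of dimension $n$ and a smooth closed real $(1,1)$ form $\alpha$. We write $dd^c=\frac{\mn}{2\pi}\partial\dbar$, $\alpha_\phi=\alpha+dd^c\phi$ and $\Omega_\phi=\omega+\mn\alpha_\phi$. When $\int_X\Omega_0^n$ is nonzero, with argument $\hat\theta$, the space of {\em almost calibrated} $(1,1)$ forms is
\[
\mathcal H=\{\phi\in C^\infty(X)~|~{\rm Re}(e^{-\mn\hat\theta}\Omega_\phi^n)>0\}.
\]
Collins-Yau \cite{CY} introduced a Kempf-Ness functional $\mathcal J$ on $\mathcal H$, determined up to a constant by
\[
\delta\mathcal J(\psi)=-\int_X\psi\,{\rm Im}(e^{-\mn\hat\theta}\Omega_\phi^n).
\]
Its critical points are the solutions of the deformed Hermitian-Yang-Mills (dHYM) equation. In the hypercritical phase this variational picture is well developed. The functional $\mathcal J$ is convex along weak geodesics \cite{CY}, the completion of $\mathcal H$ is a ${\rm CAT}(0)$ space by work of Chu-Collins-Lee \cite{CCL}, and Chu-Lee \cite{CL} showed that solvability is equivalent to properness of $\mathcal J$.

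In that range every $\alpha_\phi$ with $\phi\in\mathcal H$ is K\"ahler. At lower phases this fails. In the next range, what survives is that $\alpha_\phi$ has at most one negative eigenvalue after a multiple of $\omega$ is added. The basic fact about such forms is Demailly's holomorphic Morse inequality \cite{Dem}. Let $X(\alpha,q)$ be the set where $\alpha$ has $q$ negative and $n-q$ positive eigenvalues, and put $X(\alpha,\leq1)=X(\alpha,0)\cup X(\alpha,1)$. If $[\alpha]$ is the first Chern class of a line bundle, then
\begin{equation}\label{eq: Morse}
\vol([\alpha])\geq\int_{X(\alpha,\leq 1)}\alpha^n .
\end{equation}
The theory of $\mathcal H$, however, concerns arbitrary real classes. For these, with the volume defined as in \cite{Bou}, the inequality \eqref{eq: Morse} is the {\em transcendental Morse inequality} conjectured in \cite[Conjecture 10.1]{BDPP}. Our main result proves it on projective manifolds and their limits.

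\begin{definition}
$X$ has an {\em algebraic approximation} if it is the fiber over a point $0$ of a proper holomorphic submersion whose fibers over some sequence of points tending to $0$ are projective.
\end{definition}

Projective manifolds, tori and hyperk\"ahler manifolds have this property. So do all compact K\"ahler surfaces, by Kodaira \cite{Kod}, and all compact K\"ahler threefolds, by Lin \cite{Lin}.

\begin{theorem}\label{thm: Morse}
Suppose $X$ has an algebraic approximation. Then \eqref{eq: Morse} holds for every smooth closed real $(1,1)$ form $\alpha$. In particular, $[\alpha]$ contains a K\"ahler current whenever $\int_{X(\alpha,\leq1)}\alpha^n>0$.
\end{theorem}

The inequality was known for real N\'eron-Severi classes \cite{Dem,Bou}, and on some special manifolds, such as hyperk\"ahler manifolds, where it reduces to that case by deformation \cite{BDPP}. Much of the later work concerns its corollary
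\[
\vol(a-b)\geq a^n-n\,a^{n-1}\cdot b \qquad\text{for nef classes } a,b,
\]
known as the weak Morse inequality. Popovici \cite{Pop16}, following Xiao \cite{Xiao}, showed that positivity of the right hand side makes $a-b$ big, and Witt Nystr\"om \cite{WN} proved the weak inequality on projective manifolds. We know of no earlier proof of the full inequality \eqref{eq: Morse} for transcendental classes on an arbitrary projective manifold.

For variational problems one needs a version of \eqref{eq: Morse} at the level of potentials. When $\alpha$ is K\"ahler, let $E$ be the Monge-Amp\`ere energy and let $P(u)$ be the largest $\alpha$-plurisubharmonic function below $u$.

\begin{theorem}\label{thm: energy}
Suppose $X$ has an algebraic approximation and $\alpha$ is a K\"ahler form. Then every smooth function $u\geq0$ satisfies
\begin{equation}\label{eq: energy}
\int_0^1\int_{X(\alpha_{tu},\leq1)}u\,\alpha_{tu}^n\,dt\leq E(P(u)).
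\end{equation}
In particular, if $\phi\in C^\infty(X)$ and $\alpha_\phi$ has at least $n-1$ positive eigenvalues at every point, then $E(\phi)\leq E(P(\phi))$.
\end{theorem}

We now return to $\mathcal H$. On surfaces, Theorem~\ref{thm: energy} takes the place of the convexity along geodesics used in the hypercritical phase. Here and below $\hat\theta$ denotes the lifted phase (see Section~\ref{sec: background}).

\begin{theorem}\label{thm: surface}
Let $X$ be any compact K\"ahler surface. In every phase, a solution of the dHYM equation minimizes $\mathcal J$ over $\mathcal H$. If $0<\hat\theta\leq\frac\pi2$ and $\alpha$ is the solution, then $\gamma=\alpha+\cot\hat\theta\,\omega$ is K\"ahler and, for all $\phi\in\mathcal H$,
\begin{equation}\label{eq: coercive}
\frac{\mathcal J(\phi)-\mathcal J(0)}{\sin\hat\theta}\geq\int_X(\phi-P(\phi))\,\gamma^2+\left(\int_XP(\phi)\,\gamma^2-E(P(\phi))\right),
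\end{equation}
where $P$ and $E$ are taken with respect to $\gamma$.
\end{theorem}

The last term is Aubin's functional of $P(\phi)$, so \eqref{eq: coercive} is a properness estimate. In higher dimensions we obtain an obstruction to the existence of almost calibrated forms.

\begin{corollary}\label{cor: obstruction}
Suppose $X$ has an algebraic approximation, $n\geq2$, and $\mathcal H$ is non-empty with $\hat\theta>(n-3)\frac\pi2$. Then
\[
\vol([\alpha]-t[\omega])\geq\int_X(\alpha-t\omega)^n\qquad\text{for all }t\leq\tan\left(\tfrac{\hat\theta}{2}-(n-1)\tfrac\pi4\right).
\]
\end{corollary}

Our starting point is the one used by Laeng \cite{Lae} and Popovici \cite{Pop13}. One approximates $k[\alpha]$ by integral classes and obtains line bundles $L_k$ on which $\dbar^2$ is small but not zero. This gives many sections $\sigma$ with $\|\dbar\sigma\|$ polynomially small in $k$. That is not enough, since a section concentrated at any point where $\alpha>0$ has the same property. To detect the volume, $\|\dbar\sigma\|$ must be exponentially small, at an arbitrarily large rate.

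The new ingredient is that on a projective manifold $\dbar^2$ can be pushed into an arbitrarily thin neighborhood of an ample divisor. Such a neighborhood has small capacity. As a result, a small fraction of $k^n$ linear conditions suffices to make the defect negligible to exponential order. The rest of the proof adapts known ideas: concentration on the contact set as in Berman \cite{Ber}, the variation of determinants as in \cite{BGS,BB}, and semicontinuity of the volume under deformation as in \cite{Bou,BDPP}.

The method does not reach K\"ahler manifolds without an algebraic approximation, which exist from dimension four on \cite{Voi}. We also do not address the metric structure of $\mathcal H$ at low phases.

The paper is arranged as follows. Section~\ref{sec: background} collects the facts we need about $\mathcal H$, envelopes and spectral asymptotics. Section~\ref{sec: small} constructs the bundles $L_k$ and studies their exponentially small eigenvalues. Theorems~\ref{thm: Morse} and~\ref{thm: energy} are proved in Section~\ref{sec: Morse}. Section~\ref{sec: H} contains the applications to $\mathcal H$ and two examples.

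\section{Background}\label{sec: background}

\subsection{The lifted phase}
Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\alpha_\phi$ with respect to $\omega$, and set $\Theta(\alpha_\phi)=\sum_i\arctan\lambda_i$. If $\mathcal H\neq\emptyset$, then $\hat\theta$ has a unique lift to $(-n\frac\pi2,n\frac\pi2)$ for which
\[
\mathcal H=\{\phi~|~|\Theta(\alpha_\phi)-\hat\theta|<\tfrac\pi2\};
\]
see \cite[Section 2]{CCL}. The dHYM equation reads $\Theta(\alpha_\phi)=\hat\theta$, and the phase is {\em hypercritical} if $\hat\theta>(n-1)\frac\pi2$.

\subsection{Envelopes and contact sets}
Let $\mu_q(\alpha)$ be the measure $(-1)^q\mathbf 1_{X(\alpha,q)}\alpha^n$. Its density is continuous and depends continuously on $\alpha$. The right hand side of \eqref{eq: Morse} is the total mass of $\mu_0(\alpha)-\mu_1(\alpha)$. The {\em contact set} of $\alpha$ is
\[
K(\alpha)=\{x\in X~|~\text{some $v\in\PSH(X,\alpha)$ has $v\leq0$ and $v(x)=0$}\}.
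\]
We have $\alpha\geq0$ on $K(\alpha)$. If $[\alpha]$ is not pseudoeffective, then $K(\alpha)$ is empty and $\vol([\alpha])=0$. Otherwise $K(\alpha_u)=\{P(u)=u\}$ for smooth $u$, and the non-pluripolar Monge-Amp\`ere measure of $P(u)$ equals $\mathbf 1_{K(\alpha_u)}\alpha_u^n$ \cite{BD,DT}. Its total mass is the volume. Hence in all cases
\begin{equation}\label{eq: volK}
\vol([\alpha])=\int_{K(\alpha)}\mu_0(\alpha).
\end{equation}

When $\alpha$ is K\"ahler, the energy of a smooth or bounded $\alpha$-plurisubharmonic function $v$ is $E(v)=\frac1{n+1}\sum_{j=0}^n\int_Xv\,\alpha_v^j\wedge\alpha^{n-j}$. For smooth $v$ it equals $\int_0^1\int_Xv\,\alpha_{tv}^n\,dt$. By \cite{BB,BBGZ}, the derivative of $t\mapsto E(P(tu))$ is $\int_Xu\,\alpha_{P(tu)}^n$. Therefore
\begin{equation}\label{eq: EK}
E(P(u))=\int_0^1\int_{K(\alpha_{tu})}u\,\mu_0(\alpha_{tu})\,dt.
\end{equation}

We will use Hartogs' lemma in the following form. A sequence of plurisubharmonic functions $v_j$ on a ball, locally uniformly bounded above, has a subsequence which converges either locally uniformly to $v\equiv-\infty$, or in $L^1_{loc}$ to a plurisubharmonic function $v$. In both cases $\limsup v_j(x_j)\leq v(x)$ whenever $x_j\to x$.

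\begin{lemma}\label{lem: closed}
Let $X_j$ be fibers of a proper holomorphic submersion, possibly a trivial one, tending to the fiber $X$. Identify them with $X$ by a smooth trivialization. Let $\alpha_j$ be closed real $(1,1)$ forms on $X_j$ converging smoothly to $\alpha$. If $x_j\in K(\alpha_j)$ and $x_j\to x$, then $x\in K(\alpha)$.
\end{lemma}

\begin{proof}
Choose $\alpha_j$-plurisubharmonic functions $v_j\leq0$ with $v_j(x_j)=0$. Cover $X$ by finitely many fiberwise holomorphic charts of the family. In these charts the transition maps converge, and we can choose convergent local potentials for $\alpha_j$. After passing to a subsequence, the local limits of $v_j$ therefore patch to a function $v\leq0$, which is either $\alpha$-plurisubharmonic or identically $-\infty$. Hartogs' lemma gives $v(x)=0$.
\end{proof}

In particular, contact sets are closed.

\subsection{Spectral asymptotics}
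All norms below are computed with a fixed K\"ahler metric $\omega_0$, with volume form $dV$. We put $d_k=k^n/n!$.

\begin{definition}
An {\em asymptotically holomorphic sequence} for $\alpha$ is a sequence of smooth Hermitian line bundles $L_k$ with unitary connections whose Chern forms are $k\alpha+e_k$. Here the $e_k$ lie in a bounded subset of a finite dimensional space of smooth closed real $2$-forms.
\end{definition}

The $(0,1)$ part of the connection, denoted $\dbar$, satisfies
\begin{equation}\label{eq: dbar2}
\dbar^2=-2\pi\mn\,e_k^{0,2}\wedge\cdot\,.
\end{equation}
For $f\in C^\infty(X)$ we give $L_k$-valued forms the norm $\|\sigma\|_f^2=\int_X|\sigma|^2e^{-kf}dV$. This change of metric keeps $\dbar$ fixed and replaces $\alpha$ by $\alpha_f$. Let $\Delta_f^q=\dbar\,\dbar^*+\dbar^*\dbar$ be the resulting Laplacian on $(0,q)$ forms, with eigenvalues $\lambda_j$ and orthonormal eigenforms $\sigma_j$. Suppressing $k$ from the notation, define the measures
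\[
B^q_{f,\delta}=d_k^{-1}\sum_{\lambda_j\leq\delta k}|\sigma_j|^2e^{-kf}dV.
\]
The following is the local form of Demailly's spectral theorem; compare \cite{Lae}.

\begin{proposition}\label{prop: Weyl}
Let $\mathcal F\subset C^\infty(X)$ be compact. In the total variation norm,
\[
\lim_{\delta\to0}\ \limsup_{k\to\infty}\ \sup_{f\in\mathcal F}\|B^q_{f,\delta}-\mu_q(\alpha_f)\|=0.
\]
\end{proposition}

\begin{proof}
Let $H_{k,s}=d_k^{-1}\sum_je^{-s\lambda_j/k}|\sigma_j|^2e^{-kf}dV$. By Bismut's theorem \cite{Bis}, \cite[Theorem 1.6.1]{MM}, for fixed $s>0$ the density of $H_{k,s}$ converges, uniformly in the point and in $f\in\mathcal F$, to that of
\[
H_s=\sum_{|I|=q}\ \prod_{i\in I}g_s(-a_i)\prod_{i\notin I}g_s(a_i)\ \omega_0^n,\qquad g_s(a)=\frac{a}{1-e^{-csa}}.
\]
Here $a_i$ are the eigenvalues of $\alpha_f$ with respect to $\omega_0$, and $c>0$ is a normalizing constant.

The theorem is stated for powers of a holomorphic line bundle, but its proof is local and applies here. Indeed, by finite propagation speed, the heat kernel at a point is determined up to $O(k^{-\infty})$ by the operator on a fixed ball. On that ball, $\dbar$ is the operator of a holomorphic line bundle with Chern form $k\alpha_f$, plus a zeroth order term bounded in $C^\infty$ independently of $k$. After dilating the coordinates by $\sqrt k$, this term is $O(k^{-1/2})$ with all its derivatives, so it does not affect the limit.

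Since $0\leq g_s(a)-\max(a,0)\leq(cs)^{-1}$, we have $H_s\to\mu_q(\alpha_f)$ uniformly as $s\to\infty$. Comparing the sums term by term gives
\[
H_{k,s}-e^{-s\delta/2}H_{k,s/2}\leq B^q_{f,\delta}\leq e^{s\delta}H_{k,s}.
\]
Take $s=\delta^{-2}$ on the left and $s=\delta^{-1/2}$ on the right.
\end{proof}

\section{Exponentially small eigenvalues}\label{sec: small}

Throughout this section $X$ is projective. Fix an ample divisor $D=\{s=0\}$ and a metric on $\mathcal O(D)$ with positive Chern form $\omega_0$ and $|s|\leq1$. Put
\[
\ell=\log|s|^2,\qquad T_R=\{\ell<-R\},
\]
so that $dd^c\ell=-\omega_0$ on $X\setminus D$. We also fix $u\in C^\infty(X)$ and consider the weights $f=tu$ for $t\in[0,1]$. Theorem~\ref{thm: Morse} only needs the case $u=0$. For $A>0$ let
\[
S_{f,A}=d_k^{-1}\sum_{\lambda_j\leq e^{-Ak}}|\sigma_j|^2e^{-kf}dV,
\]
where the sum is over eigensections of $\Delta^0_f$. We will bound the mass of $S_{f,A}$ from below, and then show that it concentrates on the contact set.

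\subsection{Some estimates near the divisor}

\begin{lemma}\label{lem: adapted}
For every $R>0$ there is an asymptotically holomorphic sequence for $\alpha$ such that every $e_k^{0,2}$ is supported in $T_R$.
\end{lemma}

\begin{proof}
Let $\beta_1,\dots,\beta_b$ be closed real $2$-forms representing a basis of $H^2(X,\mathbb R)$. Each $\beta_i^{0,2}$ is $\dbar$-closed. Since $X\setminus D$ is Stein, $\beta_i^{0,2}=\dbar\gamma_i$ there for some smooth $(0,1)$ form $\gamma_i$. Let $\zeta$ be a smooth function which vanishes near $D$ and equals $1$ outside a compact subset of $T_R$. The form
\[
\beta_i'=\beta_i-d\big(\zeta(\gamma_i+\overline{\gamma_i})\big)
\]
is smooth on $X$ and cohomologous to $\beta_i$. Its $(0,2)$ part $\beta_i^{0,2}-\dbar(\zeta\gamma_i)$ is supported in $T_R$.

The integral classes form a lattice in $H^2(X,\mathbb R)$. So there are bounded real numbers $x_{k,i}$ such that, with $e_k=\sum_ix_{k,i}\beta_i'$, the form $k\alpha+e_k$ has integral periods. Any such closed real form is the Chern form of a unitary connection on a smooth line bundle.
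\end{proof}

We call such a sequence {\em $R$-adapted}. The next lemma is the key estimate.

\begin{lemma}\label{lem: tube}
Given $A,\ve>0$, there is $R_0=R_0(A,\ve)$ with the following property. Let $L_k$ be an asymptotically holomorphic sequence for $\alpha$. Then there is a constant $C$ such that, for all large $k$ and all $f=tu$, the estimate
\begin{equation}\label{eq: tube}
\int_{T_{R_0}}|\sigma|^2e^{-kf}dV\leq\frac Ck\left(\|\dbar\sigma\|_f^2+e^{-Ak}\|\sigma\|_f^2\right)
\end{equation}
holds on a subspace of $C^\infty(X,L_k)$ of codimension at most $\ve d_k$.
\end{lemma}

\begin{proof}
Choose $C_0>0$ with $\alpha_{tu}\leq C_0\omega_0$ for all $t\in[0,1]$. Choose $\eta>0$ so small that
\[
\big((C_0+\eta)^n-C_0^n\big)\int_X\omega_0^n<\frac{\ve}{16}.
\]
Then choose $R_0>4$ so large that $\eta(R_0/2-2)\geq A$, and that $N=T_{R_0/2}$ satisfies $C_0^n\int_N\omega_0^n<\ve/16$.

Let $M:\mathbb R\to\mathbb R$ be smooth and convex, with $M(x)=0$ for $x\leq-1$ and $M(x)=x$ for $x\geq1$. Put
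\[
\psi=\eta\,M(\ell+R_0-1).
\]
This is a smooth nonnegative function on $X$. It vanishes on $T_{R_0}$, and $\psi\geq A$ outside $T_{R_0/2+1}$. The closed form
\[
\tau=\eta\,\omega_0+dd^c\psi=\eta(1-M')\,\omega_0+\eta M''\,\tfrac{\mn}{2\pi}\partial\ell\wedge\dbar\ell
\]
is semipositive and cohomologous to $\eta\,\omega_0$. Since $\alpha_{f+\psi}\leq C_0\omega_0+\tau$, we get
\[
\int_N\mu_0(\alpha_{f+\psi})\leq\int_N(C_0\omega_0+\tau)^n\leq C_0^n\int_N\omega_0^n+\big((C_0+\eta)^n-C_0^n\big)\int_X\omega_0^n<\frac\ve8 .
\]
By Proposition~\ref{prop: Weyl} there is $\delta_0>0$ such that $B^0_{f+\psi,\delta_0}(N)\leq\ve/4$ for all large $k$ and all $t$.

We work with the norm $\|\cdot\|_{f+\psi}$. Let $\Pi$ be the spectral projection of $\Delta^0_{f+\psi}$ onto $[0,\delta_0k]$. The operator $\Pi\circ\mathbf 1_N$ has squared Hilbert-Schmidt norm $d_kB^0_{f+\psi,\delta_0}(N)\leq\ve d_k/4$. So it has at most $\ve d_k$ singular values larger than $\frac12$. Let $Y$ be the span of the corresponding right singular vectors. If a smooth section $w$ is supported in $N$ and orthogonal to $Y$, then $\|\Pi w\|_{f+\psi}\leq\frac12\|w\|_{f+\psi}$. Hence
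\begin{equation}\label{eq: gap}
\|\dbar w\|_{f+\psi}^2\geq\delta_0k\,\|w-\Pi w\|^2_{f+\psi}\geq\tfrac34\delta_0k\,\|w\|^2_{f+\psi}.
\end{equation}

Fix a cutoff $0\leq\chi\leq1$ supported in $N$ and equal to $1$ on $T_{R_0/2+1}$. The condition $\chi\sigma\perp Y$ defines a subspace of codimension at most $\ve d_k$. Apply \eqref{eq: gap} to $w=\chi\sigma$. On $T_{R_0}$ we have $\chi=1$ and $\psi=0$, so $\|w\|^2_{f+\psi}$ dominates the left hand side of \eqref{eq: tube}. Since $\psi\geq0$ everywhere and $\psi\geq A$ on the support of $d\chi$,
\[
\|\dbar w\|^2_{f+\psi}\leq2\|\dbar\sigma\|_f^2+2\sup|\dbar\chi|^2\,e^{-Ak}\|\sigma\|_f^2 .
\]
This proves \eqref{eq: tube}.
\end{proof}

For a holomorphic line bundle, $\dbar$ sends eigensections with nonzero eigenvalue to eigenforms with the same eigenvalue. Lemma~\ref{lem: tube} recovers an approximate form of this down to the scale $e^{-Ak}$.

\begin{proposition}\label{prop: count}
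Let $A,\ve,\delta>0$, and let $L_k$ be $R$-adapted with $R\geq R_0(A,\ve)$. For $f=tu$, let $V$ be the span of the eigensections of $\Delta_f^0$ with eigenvalues in $(e^{-Ak},\delta k]$. Then for all large $k$ and all $t$, there is a subspace $W\subset\dbar V$ of codimension at most $\ve d_k$ such that
\begin{equation}\label{eq: W}
\langle\Delta^1_f\rho,\rho\rangle_f\leq2\delta k\,\|\rho\|_f^2\qquad\text{for all }\rho\in W.
\end{equation}
Consequently,
\begin{equation}\label{eq: count}
S_{f,A}(X)\geq B^0_{f,\delta}(X)-B^1_{f,2\delta}(X)-\ve .
\end{equation}
\end{proposition}

\begin{proof}
Let $\sigma\in V$ and $\rho=\dbar\sigma$. Expanding $\sigma$ in eigensections gives
\[
e^{-Ak}\|\sigma\|_f^2\leq\|\rho\|_f^2,\qquad\|\dbar^*\rho\|_f^2=\|\Delta_f^0\sigma\|_f^2\leq\delta k\,\|\rho\|_f^2 .
\]
In particular $\dbar$ is injective on $V$. Suppose that $\sigma$ also lies in the subspace of Lemma~\ref{lem: tube}. The forms $e_k^{0,2}$ are uniformly bounded and supported in $T_R\subset T_{R_0}$. So \eqref{eq: dbar2} and \eqref{eq: tube} give
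\[
\|\dbar\rho\|_f^2\leq C'\int_{T_{R_0}}|\sigma|^2e^{-kf}dV\leq\frac{2CC'}{k}\|\rho\|_f^2\leq\delta k\,\|\rho\|_f^2
\]
for large $k$. Adding the bounds for $\dbar\rho$ and $\dbar^*\rho$ proves \eqref{eq: W}. By the min-max principle, $\dim W\leq d_kB^1_{f,2\delta}(X)$. Since $\dim V=d_k(B^0_{f,\delta}(X)-S_{f,A}(X))$, we obtain \eqref{eq: count}.
\end{proof}

\subsection{Concentration on the contact set}
By Lemma~\ref{lem: closed}, the set
\[
\mathcal K=\{(x,t)\in X\times[0,1]~|~x\in K(\alpha_{tu})\}
\]
is closed. For $\Sigma\subset X\times[0,1]$ we write $\Sigma_t\subset X$ for its slice at $t$.

\begin{proposition}\label{prop: concentrate}
Let $\Sigma\subset X\times[0,1]$ be a compact set disjoint from $\mathcal K$ and from $D\times[0,1]$. There is $A_0$ such that, for all $A,R\geq A_0$ and every $R$-adapted sequence,
\[
\lim_{k\to\infty}\ \sup_{t\in[0,1]}S_{tu,A}(\Sigma_t)=0.
\]
\end{proposition}

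\begin{proof}
Suppose not. Then for each $j$ the conclusion fails for some $A_j,R_j\geq j$ and some $R_j$-adapted sequence. By Proposition~\ref{prop: Weyl}, the total mass of $S_{tu,A_j}$ is bounded as $k\to\infty$. So there is $c_j>0$ such that, for arbitrarily large $k$, some unit eigensection with eigenvalue at most $e^{-jk}$ has mass at least $c_j$ on the slice $\Sigma_t$ of its weight. Taking $k=k_j$ large, we obtain $t_j\in[0,1]$ and sections $\sigma_j$ with
\begin{equation}\label{eq: contra}
\|\sigma_j\|_{t_ju}=1,\qquad\|\dbar\sigma_j\|^2_{t_ju}\leq e^{-jk_j},\qquad\int_{\Sigma_{t_j}}|\sigma_j|^2e^{-k_jt_ju}dV\geq e^{-k_j/j}.
\end{equation}
We may assume $t_j\to t$. We will construct an $\alpha$-plurisubharmonic function $v\leq tu$ which touches $tu$ at a point of $\Sigma_t$.

Cover $X\setminus D$ by countably many coordinate balls $B$, each relatively compact in a larger coordinate ball $B'\Subset X\setminus D$. Write $\alpha=dd^c\varphi_B$ on $B'$. For $j$ large, depending on $B$, the ball $B'$ misses $T_{R_j}$. The forms $e_k$ of the $j$-th sequence are then of type $(1,1)$ on $B'$, so $\dbar$ is integrable there. Moreover $e_k=dd^cr_k$ on $B$, with $r_k$ bounded independently of $k$. Hence $L_k|_B$ has a holomorphic frame of squared norm $e^{-k\varphi_B-r_k}$. We may take $k_j\geq j$ so large that $|r_{k_j}|\leq k_j/j$ on each of the first $j$ balls for which $B'$ misses $T_{R_j}$.

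Let $F_j$ be the function representing $\sigma_j$ in this frame. Below, $C$ denotes constants which depend on the balls but not on $j$. By \eqref{eq: contra}, $\int_B|\dbar F_j|^2\leq e^{(C-j)k_j}$. Solving the $\dbar$-equation on $B$ in the unweighted $L^2$ space, we find a holomorphic function $h_j$ with
\begin{equation}\label{eq: correct}
\int_B|F_j-h_j|^2\leq e^{(C-j)k_j}.
\end{equation}
The function
\[
v_{j,B}=k_j^{-1}\log|h_j|^2-\varphi_B
\]
is $\alpha$-plurisubharmonic on $B$, or identically $-\infty$. By \eqref{eq: contra} and \eqref{eq: correct},
\[
\int_B|h_j|^2e^{-k_j(\varphi_B+t_ju)}\leq Ce^{k_j/j}.
\]
The mean value inequality on small balls then shows that $\limsup_jv_{j,B}\leq tu$, locally uniformly on $B$. After passing to a diagonal subsequence, $v_{j,B}$ converges on every $B$, in the sense of Hartogs' lemma, to a limit $v_B\leq tu$.

Consider two overlapping balls $B$ and $\tilde B$. By \eqref{eq: correct}, the two holomorphic corrections of $\sigma_j$ differ by a holomorphic section of squared $L^2$ norm at most $e^{(C-j)k_j}$. By the mean value inequality, a bound of the same form holds pointwise on compact subsets of $B\cap\tilde B$. So for every fixed $m$,
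\[
\max(v_{j,B},-m)-\max(v_{j,\tilde B},-m)\to0
\]
locally uniformly on the overlap. It follows that $v_B=v_{\tilde B}$ there. The limits therefore define a function $v\leq tu$ on the connected manifold $X\setminus D$, which is either $\alpha$-plurisubharmonic or identically $-\infty$.

The projection of $\Sigma$ to $X$ is covered by finitely many compact subsets of our balls. By \eqref{eq: correct} and the last inequality in \eqref{eq: contra}, after passing to a subsequence there are a ball $B$ and points $x_j\in\Sigma_{t_j}$, converging to some $x\in B$, such that
\[
v_{j,B}(x_j)\geq t_ju(x_j)-o(1).
\]
Hartogs' lemma gives $v(x)\geq tu(x)$, so $v\not\equiv-\infty$. Being bounded above, $v$ extends across $D$ to an $\alpha$-plurisubharmonic function $v\leq tu$ on $X$. Thus $(x,t)\in\mathcal K\cap\Sigma$, a contradiction.
\end{proof}

\section{The Morse inequalities}\label{sec: Morse}

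We first assume that $X$ is projective. The general case is deduced in Section~\ref{sec: deform}.

\subsection{Proof of Theorem \ref{thm: Morse}}
Take $u=0$ and write $\mu_q=\mu_q(\alpha)$. Given $\ve>0$, choose an open set $U\supset K(\alpha)\cup D$ with $\mu_0(U)\leq\mu_0(K(\alpha))+\ve$. Let $A=A_0$ be given by Proposition~\ref{prop: concentrate} for $\Sigma=(X\setminus U)\times[0,1]$. Choose an $R$-adapted sequence with $R\geq\max(A_0,R_0(A,\ve))$.

For every $\delta>0$ and large $k$ we have $S_{0,A}\leq B^0_{0,\delta}$ as measures. So Propositions~\ref{prop: count} and~\ref{prop: concentrate} give
\[
B^0_{0,\delta}(X)-B^1_{0,2\delta}(X)-\ve\leq S_{0,A}(X)\leq B^0_{0,\delta}(U)+o(1)
\]
as $k\to\infty$. Let $k\to\infty$ and then $\delta\to0$. Proposition~\ref{prop: Weyl} yields
\[
\mu_0(X)-\mu_1(X)\leq\mu_0(K(\alpha))+2\ve .
\]
By \eqref{eq: volK}, this proves \eqref{eq: Morse}. A class of positive volume contains a K\"ahler current \cite{Bou}, which gives the last assertion. \qed

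\subsection{Proof of Theorem \ref{thm: energy}}
We follow the product of the small eigenvalues along the path $tu$. Write $\mu_{q,t}=\mu_q(\alpha_{tu})$, $a=\sup u$ and $m=\int_X\alpha^n$. Given $0<\ve<1$, we make the following choices in order.
\begin{enumerate}
\item Choose an open set $\mathcal U\supset\mathcal K\cup(D\times[0,1])$ with $\int_0^1\mu_{0,t}(\mathcal U_t\setminus\mathcal K_t)\,dt\leq\ve$.
\item Let $A=A_0$ be given by Proposition~\ref{prop: concentrate} for the complement of $\mathcal U$, and put $\ve'=\ve/(A+1)$.
\item Choose an $R$-adapted sequence with $R\geq\max(A_0,R_0(A,\ve'),R_0(A+a,\ve'))$.
\item Choose $0<\delta\leq\ve^4$ so small that, for large $k$ and all $t$, the errors in Proposition~\ref{prop: Weyl} at the levels $\delta$, $2\delta$ and $\sqrt\delta$ are at most $\ve'$.
\end{enumerate}
Below, $k$ is large and $C$ depends only on $\alpha$ and $u$.

Conjugating by $e^{-ktu/2}$ turns $\Delta^0_{tu}$ into a family of self-adjoint elliptic operators, polynomial in $t$, with a fixed domain. By Rellich's theorem, its eigenvalues $\lambda_j(t)$ and orthonormal eigensections can be chosen real analytic in $t$. Define
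\[
G(\lambda)=\frac1k\log\frac{\min\{\max(\lambda,e^{-Ak}),\delta k\}}{\delta k},\qquad\mathcal T(t)=d_k^{-1}\sum_jG(\lambda_j(t)).
\]
We have $-A_k\leq G\leq0$, where $A_k=A+k^{-1}\log(\delta k)\leq A+1$. The value $-A_k$ is taken for $\lambda\leq e^{-Ak}$, and the value $0$ for $\lambda\geq\delta k$. The Rayleigh quotients for the weights $tu$ and $t'u$ differ by a factor of at most $e^{ka|t-t'|}$. Hence only finitely many terms contribute to $\mathcal T$, and $\mathcal T$ is Lipschitz.

\medskip
\noindent{\bf Step 1:} {\em the endpoints.}
Since $\alpha$ is K\"ahler, $\mu_{0,0}(X)=m$ and $\mu_{1,0}=0$. Thus
\[
\mathcal T(0)\geq-A_kB^0_{0,\delta}(X)\geq-A_k(m+\ve').
\]
By \eqref{eq: count} with $A+a$ in place of $A$, at least $(m-3\ve')d_k$ eigenvalues at $t=0$ are at most $e^{-(A+a)k}$. By the min-max principle, at least as many eigenvalues at $t=1$ are at most $e^{-Ak}$. So $\mathcal T(1)\leq-A_k(m-3\ve')$, and
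\begin{equation}\label{eq: ends}
\mathcal T(1)-\mathcal T(0)\leq4A_k\ve'\leq4\ve .
\end{equation}

\medskip
\noindent{\bf Step 2:} {\em the derivative.}
Let $\sigma_j$ be a unit eigensection with $\lambda_j>0$, and put $\rho_j=\lambda_j^{-1/2}\dbar\sigma_j$. Differentiating the Rayleigh quotient gives
\[
\frac{d}{dt}\log\lambda_j=k\int_Xu\,(|\sigma_j|^2-|\rho_j|^2)\,e^{-ktu}dV.
\]
Hence, for almost every $t$,
\begin{equation}\label{eq: deriv}
\mathcal T'(t)=\int_Xu\,(B^0_{tu,\delta}-S_{tu,A})-d_k^{-1}\sum_{e^{-Ak}<\lambda_j\leq\delta k}\int_Xu\,|\rho_j|^2e^{-ktu}dV.
\end{equation}
The integrand in the first term is nonnegative, so we may discard the part over $\mathcal U_t$. By Propositions~\ref{prop: Weyl} and~\ref{prop: concentrate}, this term is at least $\int_{X\setminus\mathcal U_t}u\,\mu_{0,t}-C\ve$.

In the second term, the $\rho_j$ form an orthonormal basis of the space $\dbar V$ of Proposition~\ref{prop: count}. The sum is the trace on this space of multiplication by $u$. Replacing $\dbar V$ by its subspace $W$ changes the trace by at most $a\ve'd_k$. Let $\Pi$ be the spectral projection of $\Delta^1_{tu}$ onto $[0,\sqrt\delta\,k]$. By \eqref{eq: W}, a unit vector $\rho\in W$ satisfies $\|\rho-\Pi\rho\|^2_{tu}\leq2\sqrt\delta$. Therefore
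\[
\langle u\rho,\rho\rangle_{tu}\leq\langle\Pi u\Pi\rho,\rho\rangle_{tu}+C\delta^{1/4}.
\]
Sum this over an orthonormal basis of $W$. Since $\dim W\leq Cd_k$, and $\Pi u\Pi$ is a nonnegative operator of trace $d_k\int_Xu\,B^1_{tu,\sqrt\delta}$, we get
\[
d_k^{-1}\sum_{e^{-Ak}<\lambda_j\leq\delta k}\int_Xu\,|\rho_j|^2e^{-ktu}dV\leq\int_Xu\,\mu_{1,t}+C\ve .
\]

\medskip
\noindent{\bf Step 3:} {\em conclusion.}
Insert these two bounds in \eqref{eq: deriv} and integrate in $t$. By \eqref{eq: ends} and the choice of $\mathcal U$,
\[
\int_0^1\left(\int_{X\setminus\mathcal K_t}u\,\mu_{0,t}-\int_Xu\,\mu_{1,t}\right)dt\leq C\ve .
\]
Letting $\ve\to0$ and using \eqref{eq: EK} proves \eqref{eq: energy}.

For the last assertion put $u=\phi-\inf\phi$. Each form $\alpha_{tu}=(1-t)\alpha+t\alpha_\phi$ has at least $n-1$ positive eigenvalues, so the left hand side of \eqref{eq: energy} equals $E(u)$. Adding a constant to $u$ changes $E(u)$ and $E(P(u))$ by the same amount. \qed

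\subsection{Algebraic approximations}\label{sec: deform}
Now let $X$ be a limit of projective fibers $X_j$ in a family. After resolving singularities we may assume that the base is smooth. By Kodaira-Spencer \cite{KS}, the fibers near $X$ carry smoothly varying K\"ahler metrics. Since $h^{1,1}$ is constant, the spaces of harmonic $(1,1)$ forms also vary smoothly. Write $\alpha$ as a harmonic form plus $dd^cg$. Extending the harmonic part to the nearby fibers and keeping $g$ fixed, we obtain closed real $(1,1)$ forms $\alpha_j$ on $X_j$ converging smoothly to $\alpha$. If $\alpha$ is K\"ahler, so is $\alpha_j$ for large $j$. The classes $[\alpha_j]$ need not be rational, since the projective case has been proved for all real classes.

The densities of $\mu_q(\alpha_j)$ converge uniformly to that of $\mu_q(\alpha)$. By Lemma~\ref{lem: closed}, every neighborhood of $K(\alpha)$ contains $K(\alpha_j)$ for large $j$. Hence, for every continuous $u\geq0$,
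\begin{equation}\label{eq: usc}
\limsup_{j\to\infty}\int_{K(\alpha_j)}u\,\mu_0(\alpha_j)\leq\int_{K(\alpha)}u\,\mu_0(\alpha).
\end{equation}
With $u=1$, this and \eqref{eq: volK} show that Theorem~\ref{thm: Morse} passes from $X_j$ to $X$. For Theorem~\ref{thm: energy}, apply \eqref{eq: usc} to $\alpha_{tu}$ for each $t$, and use \eqref{eq: EK} and Fatou's lemma. This completes the proofs of both theorems.

\section{Applications to the space $\mathcal H$}\label{sec: H}

\subsection{Proof of Corollary \ref{cor: obstruction}}
Let $\phi\in\mathcal H$ and let $t$ be as in the statement. If $\alpha_\phi-t\omega$ had two nonpositive eigenvalues at some point, then at that point
\[
\Theta(\alpha_\phi)\leq2\arctan t+(n-2)\frac\pi2\leq\hat\theta-\frac\pi2,
\]
which is impossible. So $(\alpha_\phi-t\omega)^n$ vanishes outside $X(\alpha_\phi-t\omega,\leq1)$, and Theorem~\ref{thm: Morse} gives the claim. \qed

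\subsection{Proof of Theorem \ref{thm: surface}}
We may assume that $\alpha$ is the solution and that $\mathcal J(0)=0$. The substitution $(\alpha,\phi,\hat\theta)\mapsto(-\alpha,-\phi,-\hat\theta)$ preserves $\mathcal J$, so we may also assume $\hat\theta\geq0$. There are three cases.

\medskip
\noindent{\bf Case 1:} $\hat\theta>\frac\pi2$. The phase is hypercritical. By \cite{CY}, any $\phi\in\mathcal H$ is joined to $0$ by a smooth $\ve$-geodesic along which $\mathcal J$ is convex (see also \cite[Section 5]{CCL}). The derivative of $\mathcal J$ vanishes at $0$, so $\mathcal J(\phi)\geq0$.

\medskip
\noindent{\bf Case 2:} $\hat\theta=0$. Here ${\rm Im}\,\Omega_\phi^2=2\omega\wedge dd^c\phi$, so $\mathcal J(\phi)=\frac{\mn}{2\pi}\int_X\partial\phi\wedge\dbar\phi\wedge\omega\geq0$.

\medskip
\noindent{\bf Case 3:} $0<\hat\theta\leq\frac\pi2$. Put $\gamma_\phi=\alpha_\phi+\cot\hat\theta\,\omega$. As observed by Jacob-Yau \cite{JY},
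\[
{\rm Im}(e^{-\mn\hat\theta}\Omega_\phi^2)=\sin\hat\theta\,\big(\gamma_\phi^2-\csc^2\hat\theta\,\omega^2\big).
\]
Since $\Theta(\alpha)=\hat\theta$, each eigenvalue $\lambda_i$ of $\alpha$ satisfies $\arctan\lambda_i>\hat\theta-\frac\pi2$. So $\gamma$ is K\"ahler, and $\gamma^2=\csc^2\hat\theta\,\omega^2$. It follows that
\begin{equation}\label{eq: JE}
\mathcal J(\phi)=\sin\hat\theta\left(\int_X\phi\,\gamma^2-E(\phi)\right).
\end{equation}

Let $\phi\in\mathcal H$. If $\gamma_\phi\leq0$ at some point, then $\Theta(\alpha_\phi)\leq2(\hat\theta-\frac\pi2)\leq\hat\theta-\frac\pi2$ there, which is impossible. So $\gamma_\phi$ has a positive eigenvalue everywhere. By Kodaira's theorem $X$ has an algebraic approximation, and Theorem~\ref{thm: energy} gives $E(\phi)\leq E(P(\phi))$. Together with \eqref{eq: JE}, this is \eqref{eq: coercive}.

The first term on the right of \eqref{eq: coercive} is nonnegative because $P(\phi)\leq\phi$. With $v=P(\phi)$, integration by parts shows that the second equals
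\[
\frac{\mn}{2\pi}\int_X\partial v\wedge\dbar v\wedge\left(\tfrac23\gamma+\tfrac13\gamma_v\right)\geq0 .
\]
Hence $\mathcal J(\phi)\geq0$. \qed

\subsection{Examples}
We end with two examples, both with $n=2$ and $0<\hat\theta\leq\frac\pi2$. They show that Theorem~\ref{thm: surface} does not follow from the concavity of $E$.

\subsubsection{The restriction to $\mathcal H$ is necessary}
The cubic form $\phi\mapsto\int_X\phi\,(dd^c\phi)^2$ is not identically zero, so it is positive for some $\phi$. By \eqref{eq: JE}, $\mathcal J(c\phi)\to-\infty$ as $c\to+\infty$. Thus $\mathcal J$ is unbounded below on $C^\infty(X)$.

\subsubsection{$\mathcal J$ is not convex along segments in $\mathcal H$}
Let $X$ be a product of two elliptic curves with a flat product metric, and let $\alpha=\tan(\hat\theta/2)\,\omega$. If $\phi$ depends only on the first factor, the eigenvalues of $\alpha_\phi$ are a function $\lambda$ and the constant $\tan(\hat\theta/2)$. Then $\phi\in\mathcal H$ exactly when $\arctan\lambda>\frac{\hat\theta}2-\frac\pi2$ everywhere, while $\gamma_\phi$ is indefinite wherever $\arctan\lambda<\hat\theta-\frac\pi2$. The function $\lambda$ can be prescribed freely subject to having mean $\tan(\hat\theta/2)$. So we can choose $\phi\in\mathcal H$ with $\gamma_\phi$ indefinite on an open set. The second derivative of $\mathcal J$ at $\phi$ in the direction $\psi$ is a positive multiple of $\int_X\mn\,\partial\psi\wedge\dbar\psi\wedge\gamma_\phi$. This is negative when $\psi$ is supported in that open set and oscillates rapidly along the second factor.

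\end{document}
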